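\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\BIS}{\#BIS}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Algorithms for the space-time Potts model and its gauge analogues on all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a fully polynomial-time randomized approximation scheme for the partition function of the ferromagnetic $q$-color Potts model in continuous time, with one free end and one monochromatic end. It applies to every graph, every $q$ and all coupling strengths, including those at first-order phase transitions. With two free ends the problem is \BIS-hard. It follows that the ground energy of the ferromagnetic quantum Potts model on any graph can be approximated in classical polynomial time.

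The same algorithm handles every ferromagnet whose interactions are given by subgroups of a finite abelian group. In particular, it approximates the ground energy of any qubit Hamiltonian that is a nonpositive combination of $X$-type and $Z$-type Pauli strings, with no assumption of locality, commutation or a spectral gap. This class contains $\mathbb Z_2$ lattice gauge theory in every dimension and the toric code in longitudinal and transverse fields. The proof couples two copies of a birth--death chain so that one dominates a deformed translate of the other, and then shrinks the translation.
\end{abstract}

\maketitle

\section{Introduction}

For a graph $G=(V,E)$, the ferromagnetic Potts partition function is
\[
Z_G(q,\beta)=\sum_{\sigma\in\mathbb Z_q^V}e^{\beta m(G,\sigma)},\qquad \beta>0,
\]
where $m(G,\sigma)$ counts monochromatic edges. When $q\ge3$, approximating it is at least as hard as \BIS, the problem of approximately counting independent sets in bipartite graphs~\cite{GJ12,GSVY16}. The reductions are built from first-order phase transitions, at which an ordered and a disordered phase coexist. Polynomial-time algorithms at low temperature therefore make assumptions that identify the phases in advance. Carlson, Davies, Fraiman, Kolla, Potukuchi and Yap~\cite{CDF+22} showed that very weak expansion suffices when $q$ is large and $\beta$ avoids a window around the order--disorder threshold. They asked about closing that window, weakening the expansion, reaching all $q\ge3$, and allowing non-integer $q$.

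We show that all four restrictions can be removed for the space-time version of the model. Fix nonnegative weights $(J_e)_{e\in E}$ and $(\Gamma_v)_{v\in V}$, and consider the symmetric matrix indexed by $\mathbb Z_q^V$
\begin{equation}\label{eq:potts}
A=\sum_{e\in E}J_eP_e+\sum_{v\in V}\Gamma_vQ_v .
\end{equation}
Here $P_e$ is the diagonal matrix indicating that $e$ is monochromatic, and $Q_v$ is the stochastic matrix that gives $v$ a uniformly random color. The matrix $-A$ is the Hamiltonian of the ferromagnetic \emph{quantum Potts model}, so its ground energy is $-\lambda(A)$, where $\lambda$ denotes the largest eigenvalue. Write $\one$ for the all-ones vector and $\delta_0$ for the indicator of the all-zero coloring. We study
\begin{equation}\label{eq:Z}
Z(A)=\langle\one,e^A\delta_0\rangle .
\end{equation}

By the Lie product formula, $Z(A)$ is a limit of normalized classical Potts partition functions. The underlying graph is the Cartesian product of $G$ with a path of length $\ell\to\infty$, and one end layer is fixed to the color $0$. Edges within a layer have coupling $J_e/\ell$, and edges between layers have coupling $\ln(1+q/(e^{\Gamma_v/\ell}-1))$. Freeing the fixed end gives $\langle\one,e^A\one\rangle$. This is \BIS-hard to approximate, because it equals $Z_G(q,\beta)$ when $J\equiv\beta$ and $\Gamma\equiv0$.

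Our results concern \eqref{eq:Z} and $\lambda(A)$. They do not give a polynomial-time algorithm for $Z_G(q,\beta)$ itself, which remains open.

\subsection{Our results}

Throughout, $W\ge1$ is an upper bound on the sum of all weights. An \emph{FPRAS} returns an $\eps$-relative approximation with probability at least $3/4$, in time polynomial in the input size, $W$ and $1/\eps$. An \emph{additive approximation scheme} returns a value within $\pm\eps$, with the same guarantees. As usual for Hamiltonian problems, the weights are thus measured in unary.

\begin{theorem}\label{thm:potts}
For all graphs $G$, integers $q\ge2$ and nonnegative weights $J,\Gamma$, the matrix \eqref{eq:potts} admits
\begin{enumerate}
\item an FPRAS for $Z(A)$, and
\item an additive approximation scheme for $\lambda(A)$.
\end{enumerate}
The corresponding statements hold for the space-time random cluster model with any real $q\ge1$.
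\end{theorem}

The random cluster version is defined in Section~\ref{sec:words}. The proof uses only that the terms of \eqref{eq:potts} come from subgroups, and we work in that generality. Let $\cG$ be a finite abelian group. For subgroups $K,M\le\cG$, define orthogonal projections on $\mathbb R^{\cG}$ by
\[
(P_Kf)(x)=\one_K(x)f(x),\qquad (Q_Mf)(x)=\frac1{|M|}\sum_{y\in M}f(x+y).
\]
A \emph{subgroup ferromagnet} is a matrix
\begin{equation}\label{eq:general}
A=\sum_{K\in\mathcal B}t_KP_K+\sum_{M\in\mathcal C}t_MQ_M,\qquad t_K,t_M\ge0,
\end{equation}
where $\mathcal B$ and $\mathcal C$ are finite lists of subgroups. The input presents $\cG$ as a product of cyclic groups and each subgroup by generators, so $|\cG|$ may be exponential in the input size. For \eqref{eq:potts} we take $\cG=\mathbb Z_q^V$, the subgroups $K_{uv}=\{x:x_u=x_v\}$, and the coordinate subgroups $M_v$.

\begin{theorem}\label{thm:general}
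For subgroup ferromagnets there is an FPRAS for $Z(A)$ and an additive approximation scheme for $\lambda(A)$.
\end{theorem}

The case $\cG=\mathbb Z_2^n$ is already broad. For $S\subseteq[n]$, let $\mathsf X_S$ and $\mathsf Z_S$ be the products of the Pauli matrices $\mathsf X_i$ and $\mathsf Z_i$, respectively, over $i\in S$.

\begin{corollary}\label{cor:css}
There is a classical additive approximation scheme for the ground energy of
\[
H=-\sum_{S}J_S\,\mathsf Z_S-\sum_{S}\Gamma_S\,\mathsf X_S,\qquad J_S,\Gamma_S\ge0,
\]
given as a list of terms. The sets $S$ are arbitrary.
\end{corollary}

Examples include $\mathbb Z_2$ gauge and gauge--Higgs theories on any cell complex~\cite{FS79}, the quantum compass model, and $p$-spin ferromagnets in a transverse field on any hypergraph. So is the Hamiltonian of any CSS code, such as the toric code, perturbed by nonnegative $\mathsf X$ and $\mathsf Z$ fields. Both the signs and the zero temperature matter. Allowing $J_S<0$ makes the problem NP-hard, since it then contains maximum cut. With our signs, approximating $\operatorname{tr}e^{-H}$ is \BIS-hard even when $\Gamma\equiv0$~\cite{GJ13}.

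Under a gap assumption we can also measure the ground state.

\begin{theorem}\label{thm:ground}
Let $A$ be a subgroup ferromagnet whose two largest eigenvalues, counted with multiplicity, differ by at least a given $\Delta>0$. Let $\psi$ be the unit top eigenvector. One can sample from the distribution $\psi(x)^2$ on $\cG$, within total variation distance $\eps$, in time polynomial in the input size, $W$, $1/\Delta$ and $1/\eps$.
\end{theorem}

\subsection{An overview of techniques}

Expanding $e^A$ represents $Z(A)$ as the partition function of a process of marked points in $(0,1)$. The points are \emph{bridges}, which apply some $P_K$, and \emph{cuts}, which apply some $Q_M$. We sample this process with a birth--death chain. The chain is monotone: bridges make further bridges more likely and cuts less likely. Monotonicity alone says nothing about mixing, and the classical random cluster dynamics can be monotone and exponentially slow.

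We use two further properties. First, the weight of a configuration depends only on the \emph{order} of its points. Second, the left end is as disordered as possible and the right end is as ordered as possible. The second property means that any configuration, translated by the whole length of the interval, dominates any other. We show that this translation can be reduced almost to zero while domination is maintained. Informally, the two ends force an interface between the phases to be present. Moving that interface crosses no barrier, whereas creating one may be exponentially costly.

The translation cannot be reduced rigidly, because the points shared by the two copies hold it in place. We instead reduce it away from those points, and wait for them to die. This distorts lengths slightly, and we pay for the distortion by tilting the birth rates so that the model becomes more ordered from left to right. An inverse-polynomial tilt suffices, and it has a negligible effect on the target distribution.

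\subsection{Related work}

For the classical model, Jerrum and Sinclair~\cite{JS93} settled $q=2$. For $q\ge3$, polynomial-time algorithms beyond high temperature are known on expanders~\cite{JKP20,CDF+22}, tori~\cite{BCH+20} and random regular graphs~\cite{HJP23,GS26}, among other classes. Liu and Yin~\cite{LY26} recently gave an algorithm for all graphs, with running time $\exp(\widetilde O(|E|^{1/3}))$ at fixed accuracy.

The closest earlier results are those of Bravyi~\cite{Bra15} and of Bravyi and Gosset~\cite{BG17}. They approximate thermal partition functions, and hence ground energies, of the ferromagnetic transverse-field Ising model and of a family of two-body ferromagnets containing the XY model. Those results cover two-body special cases of Corollary~\ref{cor:css}. Their route through the thermal partition function meets \BIS-hardness for $q\ge3$ and for many-body terms. Other recent algorithms for stoquastic systems~\cite{Vuo26,Man26} apply in restricted ranges of the parameters. For arbitrary signs, the ground energy of the transverse-field Ising model is StoqMA-complete~\cite{BH17}. We know of no earlier polynomial-time algorithm for $\lambda(A)$ on all graphs for any $q\ge3$, or for the class in Corollary~\ref{cor:css}.

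Several ingredients are standard. The space-time random cluster representation is described in~\cite{AKN93,Gri08}, and spatial birth--death chains and their monotone couplings in~\cite{Pre75,KM00}. Comparing an object with its translates and decreasing the translation is the sliding method of Berestycki and Nirenberg~\cite{BN91}. That a moving interface can remove metastability is the principle behind spatial coupling~\cite{KRU11,HMU13}. Slightly deformed translations of point configurations appear in Richthammer's work on continuous symmetries~\cite{Ric07}. Our contribution is a quantitative coupling that combines these ideas for all subgroup ferromagnets.

\subsection{Organization}
Section~\ref{sec:prelim} introduces the point process and the dynamics. Section~\ref{sec:sampling} contains the coupling and the analysis of the sampler. Section~\ref{sec:counting} proves Theorems~\ref{thm:potts} and~\ref{thm:general} and Corollary~\ref{cor:css}, and Section~\ref{sec:ground} proves Theorem~\ref{thm:ground}. Section~\ref{sec:conclusion} lists open problems.

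\section{Preliminaries}\label{sec:prelim}

\subsection{The point process}\label{sec:words}

Fix a subgroup ferromagnet \eqref{eq:general}. A \emph{letter} $a$ is an entry of $\mathcal B$ (a bridge) or of $\mathcal C$ (a cut). It has a weight $t_a$ and a projection $\Pi_a$, which is $P_K$ or $Q_M$. A \emph{configuration} $\omega$ is a finite set of points $(a,\theta)$ with distinct positions $\theta\in(0,1)$, and $|\omega|$ is the number of its points. If its letters, read from left to right, form the word $a_1\cdots a_k$, we set
\[
w(\omega)=w(a_1\cdots a_k)=\langle\one,\Pi_{a_1}\cdots\Pi_{a_k}\delta_0\rangle\in(0,1].
\]
Let $\mathbf P$ be the Poisson process in which letter $a$ has intensity $t_a\,d\theta$. For a parameter $\alpha\ge0$, define
\[
Z_\alpha=e^{\sum_at_a}\,\E_{\mathbf P}\big[w^\alpha\big]
=\sum_{k\ge0}\frac1{k!}\sum_{a_1,\dots,a_k}t_{a_1}\cdots t_{a_k}\,w(a_1\cdots a_k)^\alpha,
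\]
and let $\pi$ be the probability measure with density proportional to $w^\alpha$ with respect to $\mathbf P$. Expanding the exponential in \eqref{eq:Z} shows that $Z_1=Z(A)$.

For the Potts model, draw a line $\{v\}\times[0,1]$ for each vertex. Break it at each of its cuts, and join the lines of $u$ and $v$ at each bridge $K_{uv}$. If $c(\omega)$ is the number of resulting components that do not meet $V\times\{1\}$, then
\begin{equation}\label{eq:rc}
w(\omega)=q^{\,c(\omega)-\#\text{cuts}} .
\end{equation}
For real $q\ge1$, the weights \eqref{eq:rc} define the \emph{space-time random cluster model} with one wired end. It is the case $\cG=\mathbb Z_2^V$, $\alpha=\log_2q$ of our setting. Its analogue of $\lambda(A)$ is the free energy per unit length, defined in Lemma~\ref{lem:limit}.

\subsection{Inserting a point}

Let a bridge $K$ act on subgroups by $S\mapsto S\cap K$, and a cut $M$ by $S\mapsto S+M$. For a position $\theta$ not occupied by $\omega$, define two subgroups:
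\begin{itemize}
\item $L_\omega(\theta)$ is obtained from $\cG$ by applying the points to the left of $\theta$, from left to right;
\item $R_\omega(\theta)$ is obtained from $\{0\}$ by applying the points to the right of $\theta$, from right to left.
\end{itemize}

\begin{lemma}\label{lem:ratio}
Let $r(\omega;a,\theta)=w(\omega\cup\{(a,\theta)\})/w(\omega)$, and write $L=L_\omega(\theta)$ and $R=R_\omega(\theta)$. For a bridge $K$ and a cut $M$,
\[
r(\omega;K,\theta)=\frac{|K|}{|K+(L\cap R)|},\qquad
r(\omega;M,\theta)=\frac{|M\cap(L+R)|}{|M|}.
\]
Both ratios lie in $(0,1]$. Shrinking $L$ and $R$ cannot decrease the first or increase the second.
\end{lemma}

\begin{proof}
For every subgroup $S$,
\begin{equation}\label{eq:action}
P_K\one_S=\one_{S\cap K},\qquad Q_M\one_S=\frac{|S\cap M|}{|M|}\one_{S+M}.
\end{equation}
The projections are symmetric, $\one=\one_{\cG}$ and $\delta_0=\one_{\{0\}}$. Hence the points to the left of $\theta$ carry $\one$ to a positive multiple of $\one_L$, and those to the right carry $\delta_0$ to a positive multiple of $\one_R$. It follows that
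\[
r(\omega;a,\theta)=\frac{\langle\one_L,\Pi_a\one_R\rangle}{|L\cap R|}.
\]
For a bridge, the numerator is $|L\cap R\cap K|$, and we use $|S\cap K||S+K|=|S||K|$ with $S=L\cap R$. For a cut, the numerator is $|M|^{-1}$ times the number of pairs $(x,x')\in L\times R$ with $x'-x\in M$. Each element of $L+R$ has exactly $|L\cap R|$ representations as such a difference.
\end{proof}

\subsection{The tilted dynamics}

For $0\le\eta\le1/2$, put $t_a(\theta)=t_ae^{\eta\theta}$ for bridges and $t_a(\theta)=t_ae^{-\eta\theta}$ for cuts. Let $\pi_\eta$ be defined like $\pi$, but with these intensities. The \emph{$\eta$-dynamics} is the following continuous-time Markov chain on configurations.
\begin{itemize}
\item Each point dies at rate $1$.
\item Points $(a,\theta)$ are proposed at rate $t_a(\theta)\,d\theta$, and accepted with probability $r(\omega;a,\theta)^\alpha$.
\end{itemize}
The definition of $r$ gives detailed balance with respect to $\pi_\eta$. We write $u$ for the time of this chain, and reserve $\theta$ for positions.

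\begin{lemma}\label{lem:poisson}
Let $\omega$ have law $\pi_\eta$, or be the state at a fixed time of the $\eta$-dynamics started from $\emptyset$. The number of its points with letters in a set $\mathcal A$ and positions in a set $I$ is stochastically dominated by a Poisson variable of mean $\sum_{a\in\mathcal A}\int_It_a(\theta)\,d\theta\le2W|I|$. Moreover, $\|\pi_\eta-\pi\|_{TV}\le2W\eta$.
\end{lemma}

\begin{proof}
Give every proposal an exponential lifetime of mean $1$, whether or not it is accepted. The living proposals form a Poisson process of intensity at most $t_a(\theta)$. They include every point of the chain other than the initial ones. This proves the first claim for the empty start. For $\pi_\eta$, start the chain in stationarity and let $u\to\infty$.

The density of $\pi_\eta$ with respect to $\pi$ is proportional to $e^{\eta S}$, where $S(\omega)$ is the sum of the positions of the bridges minus that of the cuts. For any event $\mathcal E$,
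\[
\Big|\frac{d}{d\eta}\pi_\eta(\mathcal E)\Big|=|\operatorname{Cov}_{\pi_\eta}(\one_{\mathcal E},S)|\le\E_{\pi_\eta}|\omega|\le2W .\qedhere
\]
\end{proof}

Sums, intersections, orders and uniform elements of subgroups are computable in polynomial time using Hermite and Smith normal forms~\cite{KB79}. Each step of the chain is therefore efficient. We describe the algorithms with exact real positions, clocks and probabilities. These numbers are only used in polynomially many comparisons with random thresholds. Computing them to polynomially many bits thus changes the resulting word with negligible probability.

\section{Sampling}\label{sec:sampling}

The main technical result of the paper is the following.

\begin{theorem}\label{thm:sample}
Let $\alpha\ge0$, $0<\eps<1$ and $\xi=\eps/(40W)$. There is an explicit time
\[
u_*=W^4\eps^{-2}\operatorname{polylog}(2W/\eps)
\]
at which the $\xi$-dynamics started from $\emptyset$ is within total variation distance $\eps$ of $\pi$.
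\end{theorem}

The bound does not depend on $\cG$, the subgroups or $\alpha$. The expected number of proposals is at most $2Wu_*$. By Markov's inequality, stopping the simulation after $2Wu_*/\eps$ proposals adds at most $\eps$ to the error. We therefore have a polynomial-time sampling scheme for $\pi$.

\subsection{Warps and domination}

Throughout this section the tilt is $\eta=\xi$, and we put $\kappa=\xi^2/2$. A \emph{warp} is a map $\varphi(\theta)=\theta+s(\theta)$ on $\mathbb R$ whose \emph{shift} $s:\mathbb R\to[\xi,1]$ is piecewise linear and $\kappa$-Lipschitz. A warp is an increasing bijection, and almost everywhere
\begin{equation}\label{eq:jacobian}
|\ln\varphi'(\theta)|\le2\kappa=\xi^2\le\xi\,s(\theta).
\end{equation}
For configurations $X$ and $Y$, write $X\preceq_\varphi Y$ if both of the following hold.
\begin{enumerate}
\item[(i)] For every bridge $(K,\theta)\in X$ with $\varphi(\theta)<1$, we have $(K,\varphi(\theta))\in Y$.
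\item[(ii)] For every cut $(M,\theta')\in Y$ with $\varphi^{-1}(\theta')>0$, we have $(M,\varphi^{-1}(\theta'))\in X$.
\end{enumerate}
When the shift is a constant $s$, we write $X\preceq_sY$. Note that $X\preceq_1Y$ holds for all $X$ and $Y$.

Theorem~\ref{thm:sample} follows from the next lemma, whose proof occupies Sections~\ref{sec:fixed} and~\ref{sec:slide}.

\begin{lemma}\label{lem:slide}
Let $X$ and $Y$ be copies of the $\xi$-dynamics, each started from $\emptyset$ or from $\pi_\xi$. They can be coupled so that $X_{u_*}\preceq_\xi Y_{u_*}$ with probability at least $1-\xi^2$. The time $u_*$ is the same for all these choices.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:sample}}

Let $X$ be the state at time $u_*$ of the chain started from $\emptyset$, and let $Y$ be that of the stationary chain. Let $h(\omega)$ be the number of bridges minus the number of cuts. Let $e(\omega)$ be the number of points in $(0,\xi]\cup[1-\xi,1)$. Lemma~\ref{lem:poisson} gives
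\[
\E e(X),\ \E e(Y)\le4W\xi,\qquad \E|X|^2,\ \E|Y|^2\le4W^2+2W\le9W^2 .
\]

Use the coupling of Lemma~\ref{lem:slide}, and let $F$ be the event that $X\preceq_\xi Y$ fails. Outside $F$, compare the restriction of $X$ to $(0,1-\xi)$, translated by $\xi$, with the restriction of $Y$ to $(\xi,1)$. They can differ only by extra bridges in $Y$ and extra cuts in $X$. Let $D$ be the number of these extra points, and put $D=0$ on $F$. Then
\[
h(Y)-h(X)\ge D-e(X)-e(Y)-(|X|+|Y|)\one_F .
\]
By Cauchy--Schwarz, the last term has expectation at most $6W\xi$. Hence
\[
\E h(Y)-\E h(X)\ge\E D-14W\xi .
\]
Now apply Lemma~\ref{lem:slide} with the roles of the chains exchanged. The coupling is different but the marginal laws are the same, and we obtain $\E h(X)-\E h(Y)\ge-14W\xi$. In the first coupling we therefore have $\E D\le28W\xi$.

Extend the first coupling by a configuration $Y'$ of law $\pi$ with $\Pr(Y\ne Y')\le2W\xi$. Except with probability
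\[
\xi^2+28W\xi+8W\xi+2W\xi\le\eps,
\]
the event $F$ does not occur, $D=e(X)=e(Y)=0$, and $Y=Y'$. In that case $Y'$ has no point in $(0,\xi]$, and $X$ is the translate of $Y'$ by $-\xi$.

The weight $w$ depends only on the order of the points. So translation by $-\xi$ carries the restriction of $\pi$ to configurations avoiding $(0,\xi]$ to its restriction to configurations avoiding $[1-\xi,1)$. For every event $\mathcal E$ it follows that $\Pr(X\in\mathcal E)\le\pi(\mathcal E)+\eps$. \qed

\subsection{Coupling along a fixed warp}\label{sec:fixed}

The two boundary conditions enter through the following comparison.

\begin{lemma}\label{lem:compare}
Suppose that $X\preceq_\varphi Y$ and $0<\theta<\varphi(\theta)<1$, where $\theta$ is unoccupied in $X$ and $\varphi(\theta)$ is unoccupied in $Y$. Then
\[
L_Y(\varphi(\theta))\subseteq L_X(\theta)\qquad\text{and}\qquad R_Y(\varphi(\theta))\subseteq R_X(\theta).
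\]
\end{lemma}

\begin{proof}
Move a position $x$ from $0$ to $\theta$, and compare $L_X(x)$ with $L_Y(\varphi(x))$. The inclusion holds at the start, because $L_X$ begins at $\cG$. A point present in both configurations applies the same inclusion-preserving map to both subgroups. By (i) and (ii), any other point is a cut of $X$, which enlarges $L_X$, or a bridge of $Y$, which shrinks $L_Y$. The inclusion is therefore preserved.

For the second inclusion, move $x$ from $\varphi^{-1}(1)$ down to $\theta$. It holds at the start because $R_Y$ begins at $\{0\}$, and it is preserved for the same reasons.
\end{proof}

\begin{lemma}\label{lem:monotone}
For every warp $\varphi$, there is a Markovian coupling of two copies of the $\xi$-dynamics that preserves the relation $X\preceq_\varphi Y$.
\end{lemma}

\begin{proof}
Consider $\theta\in(0,1)$ with $\varphi(\theta)<1$. Per unit of $d\theta$, the birth rates of $(a,\theta)$ in $X$ and of $(a,\varphi(\theta))$ in $Y$ are
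\[
b_X=t_a(\theta)\,r(X;a,\theta)^\alpha,\qquad
b_Y=t_a(\varphi(\theta))\,\varphi'(\theta)\,r(Y;a,\varphi(\theta))^\alpha .
\]
For a bridge, \eqref{eq:jacobian} gives
\[
t_a(\varphi(\theta))\varphi'(\theta)=t_a(\theta)e^{\xi s(\theta)}\varphi'(\theta)\ge t_a(\theta).
\]
Lemmas~\ref{lem:ratio} and~\ref{lem:compare} show that the ratio $r$ is also at least as large in $Y$. Thus $b_Y\ge b_X$ for bridges. For cuts both inequalities are reversed, and $b_Y\le b_X$.

Add the two points together at rate $\min(b_X,b_Y)$. At rate $|b_X-b_Y|$, add only the point with the larger rate. This is a bridge of $Y$ or a cut of $X$, so (i) and (ii) remain true.

The remaining births are those of $X$ at positions with $\varphi(\theta)\ge1$ and those of $Y$ at positions at most $\varphi(0)$. They cannot violate (i) or (ii), and we let them occur independently. Finally, each pair $(a,\theta)\in X$, $(a,\varphi(\theta))\in Y$ dies together at rate $1$, and all other points die independently. Both chains have the correct transition rates, and the relation is preserved.
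\end{proof}

\subsection{Reducing the shift: Proof of Lemma~\ref{lem:slide}}\label{sec:slide}

Suppose that $X\preceq_\varphi Y$. The \emph{anchors} are the positions of the bridges of $X$, together with the preimages under $\varphi$ of the positions of the cuts of $Y$. Conditions (i) and (ii) involve $\varphi$ only at the anchors. Consequently,
\begin{equation}\label{eq:anchor}
X\preceq_{\widetilde\varphi}Y\quad\text{for every warp $\widetilde\varphi$ that agrees with $\varphi$ at all anchors.}
\end{equation}
Under the coupling of Lemma~\ref{lem:monotone}, each anchor disappears at rate $1$. New anchors appear in a set $U\subseteq\mathbb R$ at rate at most $2W|U|$, since $e^\xi\le2$ and $\varphi'\le2$.

For a large absolute constant $C$, set
\[
N=\big\lceil C(W+\ln(1/\xi))\big\rceil,\qquad
\tau=\ln(4N),\qquad
m=\Big\lceil\frac{16WN\tau}{\kappa}\Big\rceil,\qquad
\delta=\frac{1-\xi}{m}.
\]
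We run $8m$ rounds, each of duration $\tau$. Thus $u_*=8m\tau$, which has the order stated in Theorem~\ref{thm:sample}.

We maintain a warp $\varphi$ with $X\preceq_\varphi Y$ and a \emph{level} $\bar s$. The shift always satisfies $\bar s-\delta\le s(\cdot)\le\bar s$. Initially $\bar s=1$ and $s\equiv1$. While $\bar s>\xi$, a round consists of three steps.

\begin{enumerate}
\item[I.] Replace $s$ by
\[
\widetilde s(\theta)=\max\Big\{\bar s-\delta,\ \max_{p\text{ an anchor}}\big(s(p)-\kappa|\theta-p|\big)\Big\}.
\]
This function is piecewise linear and $\kappa$-Lipschitz. Since $s$ is $\kappa$-Lipschitz, we have $\bar s-\delta\le\widetilde s\le s$, with $\widetilde s=s$ at every anchor. By \eqref{eq:anchor}, the relation is preserved.
\item[II.] Run the coupling of Lemma~\ref{lem:monotone} for time $\tau$ with the new warp.
\item[III.] If the shift equals $\bar s-\delta$ at every current anchor, call the round \emph{successful}. In that case, replace the shift by the constant $\bar s-\delta$, using \eqref{eq:anchor} again, and decrease $\bar s$ by $\delta$.
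\end{enumerate}
After $m$ successful rounds the shift is the constant $\xi$, and we keep that warp for all remaining rounds. The warp depends only on the past, and every coupling used has the correct marginal rates. Each of $X$ and $Y$ is therefore a copy of the $\xi$-dynamics.

Suppose that a round begins with $|X|+|Y|\le N$. The set $U=\{\theta:\widetilde s(\theta)>\bar s-\delta\}$ lies within distance $\delta/\kappa$ of the anchors, so $|U|\le2N\delta/\kappa$. The round succeeds if all the old anchors disappear and no new anchor appears in $U$. Conditionally on the past, its probability of failure is at most
\[
Ne^{-\tau}+2W\tau\cdot\frac{2N\delta}{\kappa}\le\frac14+\frac14 .
\]

By Lemma~\ref{lem:poisson}, at any fixed time
\[
\Pr(|X|+|Y|>N)\le2e^{2W(e-1)-N/2}\le2e^{4W-N/2}.
\]
We have $m=O(WN\ln N/\xi^2)$. So for large enough $C$, the probability that some round begins with more than $N$ points is at most $\xi^2/2$.

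For the purpose of counting, also regard as successful any round that begins with more than $N$ points or with $\bar s=\xi$. The number of successful rounds then dominates a binomial variable with parameters $8m$ and $1/2$. By Hoeffding's inequality, it is less than $m$ with probability at most $e^{-m}\le\xi^2/2$. Outside these two exceptional events, the shift has reached $\xi$ by time $u_*$. \qed

\section{Partition functions and ground energies}\label{sec:counting}

\begin{lemma}\label{lem:count}
For every $\alpha\ge0$, there is an FPRAS for $Z_\alpha$.
\end{lemma}

\begin{proof}
We use the usual telescoping product. Let $Z_\alpha(x)$ and $\pi^x$ be obtained by multiplying all bridge weights by $x\in[0,1]$. A word consisting only of cuts has $w=1$, so
\[
Z_\alpha(0)=\exp\Big(\sum_{M\in\mathcal C}t_M\Big).
\]
Let $b(\omega)$ be the number of bridges, and put $k=\lceil W\rceil$. For $1\le i\le k$, with the convention $0^0=1$,
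\begin{equation}\label{eq:telescope}
\frac{Z_\alpha((i-1)/k)}{Z_\alpha(i/k)}=\E_{\pi^{i/k}}\Big[\Big(\frac{i-1}{i}\Big)^{b(\omega)}\Big].
\end{equation}
Lemma~\ref{lem:poisson} with $\eta=0$ gives $\frac{d}{dx}\ln Z_\alpha(x)=x^{-1}\E_{\pi^x}b\le W$. Each ratio \eqref{eq:telescope} is therefore at least $1/e$, and it is the mean of a variable taking values in $[0,1]$.

Use Theorem~\ref{thm:sample} with total variation error $\eps/(100k)$. By Hoeffding's inequality, $O(k^2\eps^{-2}\ln(2k))$ samples per ratio estimate all $k$ ratios to relative error $\eps/(4k)$, with probability at least $3/4$. Dividing $Z_\alpha(0)$ by the product of the estimates gives the required approximation.
\end{proof}

Let $Z_{\alpha,T}$ be the partition function with all weights multiplied by $T>0$. Equivalently, it is the partition function of the original model on an interval of length $T$.

\begin{lemma}\label{lem:limit}
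The limit $\lambda_\alpha=\lim_{T\to\infty}T^{-1}\ln Z_{\alpha,T}$ exists, and for every $T>0$,
\[
0\le\frac{\ln Z_{\alpha,T}}{T}-\lambda_\alpha\le\frac{\alpha\ln|\cG|}{T}.
\]
Moreover, $\lambda_1=\lambda(A)$.
\end{lemma}

\begin{proof}
Split a word into a left part $y$ and a right part $z$. By \eqref{eq:action}, they carry $\one$ to $c\one_L$ and $\delta_0$ to $c'\one_R$, for some subgroups $L,R$ and constants $c,c'>0$. Then $w(y)=c$, $w(z)=c'|R|$ and $w(yz)=cc'|L\cap R|$. Therefore
\[
|\cG|^{-1}w(y)w(z)\le w(yz)\le w(y)w(z).
\]
Raising to the power $\alpha$ and integrating gives
\[
|\cG|^{-\alpha}Z_{\alpha,S}Z_{\alpha,T}\le Z_{\alpha,S+T}\le Z_{\alpha,S}Z_{\alpha,T}.
\]
The existence of the limit and the two bounds follow from Fekete's lemma.

By \eqref{eq:action} again, $e^{TA}\one$ is a nonnegative combination of indicators of subgroups, so its largest entry is at $0$. Thus $Z_{1,T}=(e^{TA}\one)(0)$ is the largest row sum of the nonnegative matrix $e^{TA}$, and is at least $e^{T\lambda(A)}$. Cauchy--Schwarz gives $Z_{1,T}\le|\cG|^{1/2}e^{T\lambda(A)}$. Hence $\lambda_1=\lambda(A)$.
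\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:potts} and~\ref{thm:general}]
Lemma~\ref{lem:count} gives the FPRAS. For the additive approximation, take $T=2(1+\alpha\ln|\cG|)/\eps$ and approximate $Z_{\alpha,T}$ within a factor of $2$. The total weight is now at most $TW$, which is polynomial. By Lemma~\ref{lem:limit}, the logarithm of the estimate divided by $T$ is within $\eps$ of $\lambda_\alpha$.

Taking $\alpha=1$ proves Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:potts} for integer $q$. Taking $\cG=\mathbb Z_2^V$ and $\alpha=\log_2q$ gives the random cluster model.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:css}]
In $\cG=\mathbb Z_2^n$, let $K_S=\{x:\sum_{i\in S}x_i=0\}$, and let $M_S$ be generated by the indicator vector of $S$. Then $\mathsf Z_S=2P_{K_S}-I$ and $\mathsf X_S=2Q_{M_S}-I$. Hence
\[
H=\sum_S(J_S+\Gamma_S)I-A,
\]
where $A$ is the subgroup ferromagnet with weights $2J_S$ and $2\Gamma_S$. Now apply Theorem~\ref{thm:general}.
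\end{proof}

\section{Sampling from the ground state}\label{sec:ground}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
Take $\alpha=1$ and multiply all weights by a parameter $T$. Sample $\omega$ from $\pi$, and output a uniform element $x$ of $L_\omega(1/2)\cap R_\omega(1/2)$.

As in Lemma~\ref{lem:limit}, write $w(\omega)=cc'|L\cap R|$ for the split at $1/2$. With respect to $\mathbf P$, the joint density of $(\omega,x)$ is proportional to $c\one_L(x)\cdot c'\one_R(x)$. The two halves of a Poisson process are independent. Integrating over them shows that the law of $x$ is proportional to
\begin{equation}\label{eq:middle}
(e^{TA/2}\one)(x)\,(e^{TA/2}\delta_0)(x).
\end{equation}

By the Perron--Frobenius theorem we may take $\psi\ge0$, and then $\langle\one,\psi\rangle\ge1$. It follows that $\psi$ is the limit of the normalized vectors $e^{TA}\one$ as $T\to\infty$. These have their largest entry at $0$, so $\psi(0)\ge|\cG|^{-1/2}$. With $\lambda=\lambda(A)$, define
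\[
f=\frac{e^{T(A-\lambda I)/2}\one}{\langle\one,\psi\rangle},\qquad
g=\frac{e^{T(A-\lambda I)/2}\delta_0}{\psi(0)} .
\]
By the gap assumption, both vectors are within $\rho=|\cG|^{1/2}e^{-T\Delta/2}$ of $\psi$ in Euclidean norm. Cauchy--Schwarz then gives
\[
\sum_x|f(x)g(x)-\psi(x)^2|\le2\rho+\rho^2 .
\]
Since \eqref{eq:middle} is proportional to $fg$, a choice of $T=O(\Delta^{-1}\ln(2|\cG|/\eps))$ makes the law of $x$ within $\eps/2$ of $\psi^2$. It remains to sample $\omega$ with error $\eps/2$, which Theorem~\ref{thm:sample} does in polynomial time.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

\subsection{The classical model}
The coupling changes the shift by the tiny amount $\delta$ in each successful round, which requires continuous positions. In a model with finitely many layers, the smallest available move is a whole layer. Such a move can require a copy of $G$ to change phase, and our argument gives no control over that. Whether $Z_G(q,\beta)$ has an FPRAS is thus untouched. It would be interesting to know how finely the interval must be discretized before polynomial mixing sets in.

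\subsection{The tilt and the running time}
The tilt is used only to absorb the Jacobian in \eqref{eq:jacobian}. We expect the untilted dynamics to mix in polynomial time as well, but have not proved this. We have not tried to optimize the exponents in Theorem~\ref{thm:sample}. We also do not know whether $\lambda(A)$ can be approximated deterministically in polynomial time.

\subsection{Non-abelian groups}
The argument relies on \eqref{eq:action}, which says that each projection sends the indicator of a subgroup to a multiple of another such indicator. This fails for averages over subgroups that are not normal. The ground energies of non-abelian gauge theories are a natural next problem.

\end{document}
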